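\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\gfp}{G(\mathbb{F}_p)}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Czip}{C_{\mathrm{zip}}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Horn}{\operatorname{Horn}}

\begin{document}

\title{On the weights of Siegel modular forms in characteristic $p$}
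\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic $p$ there are Siegel modular forms whose weights cannot occur over the complex numbers. Goldring and Koskivirta conjectured that, up to positive multiples, the weights that occur are those of sections on the stack of zips. Both the conjecture and the resulting cone of weights were known in genus at most three. We prove the conjecture for Siegel varieties of every genus and every prime not dividing the level, and we compute the cone. A multiple of $\la$ is the weight of a non-zero form if and only if $\la$ is the spectrum of $pH'-H$, where $H$ and $H'$ are positive semidefinite Hermitian matrices with the same eigenvalues. The computation rests on the filtration of the module induced from a finite group of Lie type, which Bendel, Nakano and Pillen used to study cohomology. The same method computes the zip cone of any reductive group over $\Fp$.
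\end{abstract}

\maketitle

\section{Introduction}

\subsection{} Let $k$ be an algebraic closure of $\Fp$, let $n\geq 2$, and let $N\geq 3$ be prime to $p$. Let $S$ be the moduli space over $k$ of principally polarized abelian varieties of dimension $n$ with a principal level $N$ structure. Each dominant weight $\la=(\la_1\geq\dots\geq\la_n)$ of $GL_n$ gives a vector bundle $\EE_\la$ on $S$. Its space of sections $\cM_\la$ is the space of Siegel modular forms of weight $\la$. Over the complex numbers a non-zero form has $\la_n\geq 0$ \cite{Fr}. This fails over $k$, where the Verschiebung gives a form of weight $(p,0,\dots,0,-1)$. A basic problem is to describe the cone of weights
$$
C_S=\{\la : \cM_{m\la}\neq 0\text{ for some }m\geq 1\}.
$$
The bundles $\EE_\la$ are pulled back from the stack of symplectic zips, whose definition involves only linear algebra. Sections on that stack define a second cone $\Czip\subseteq C_S$. Three questions arise.

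\vskip .25cm
\noindent
(1.1.1) Finding Vanishing Regions: Give linear inequalities that hold on $C_S$.
\vskip .15cm
\noindent
(1.1.2) The Cone Conjecture: Show that $C_S=\Czip$.
\vskip .15cm
\noindent
(1.1.3) Determining the Cone: Give a necessary and sufficient condition for $\la$ to lie in $C_S$.
\vskip .25cm

Goldring and Koskivirta \cite{GK1} proposed (1.1.2) for all Shimura varieties of Hodge type. They proved it for $n=2$, and for Picard and Hilbert modular varieties. The Hilbert case is also due to Diamond and Kassaei \cite{DK}. Koskivirta \cite{Ko1} described the sections on the stack and computed $\Czip$ for $n\leq 3$, and (1.1.2) was proved for $n=3$ and $p\geq 5$ in \cite{GK2}. For general $n$, the cone $\Czip$ contains all weights with $\la_n\geq 0$ \cite{GIK}, and the inequalities
$$
\la_1+\dots+\la_j+p(\la_{j+1}+\dots+\la_n)\geq 0
$$
give an answer to (1.1.1) \cite{Ko2}. They do not cut out the cone when $n\geq 3$. We know of no earlier answer to (1.1.2) or (1.1.3), and no computation of $\Czip$, for any $n\geq 4$.

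In this paper we answer (1.1.2) and (1.1.3) for all $n$, $N$ and $p$ (cf.\ Theorem~\ref{T:main}). We show that $C_S=\Czip$, and that $\la$ lies in this cone if and only if it is the list of eigenvalues of
$$
pH'-H
$$
for positive semidefinite Hermitian matrices $H$ and $H'$ with the same spectrum. Horn's inequalities turn this into an explicit finite system of linear inequalities. In particular the cone is rational polyhedral and does not depend on $N$. As an example, a weight $(a,b,\dots,b)$ lies in $C_S$ exactly when $a+(p+p^2+\dots+p^{n-1})b\geq 0$ (cf.\ Corollary~\ref{C:two}). In Section~\ref{S:other} we compute the zip cone of an arbitrary reductive group over $\Fp$ (cf.\ Theorem~\ref{T:general}). The cone conjecture for other Shimura varieties is not treated here. Nor do we decide which multiples of $\la$ occur at a given level.

The computation of the cone uses an idea of Bendel, Nakano and Pillen \cite{BNP1}, \cite[Sections 2.3--2.5]{BNP2}. To study a finite group of Lie type, they induce the trivial module to the ambient algebraic group and filter the result by the modules $H^0(\nu)\otimes H^0(\nu^*)^{(r)}$. Vanishing for the finite group can then be tested one factor at a time. We observe that the polynomials in the Hasse--Witt matrix of an abelian variety form the part of this induced module indexed by partitions $\nu$. Testing the factors leads to the Littlewood--Richardson coefficients $c^{\,p\nu}_{\la,\nu}$.

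Several other ideas are borrowed. Lemma~\ref{L:cov} is a matrix version of Koskivirta's formula for sections on the stack, and the norm used in Theorem~\ref{T:norm} also comes from \cite{Ko1}. The comparison of a filtered algebra with its associated graded algebra follows Grosshans \cite{Gr}. Restricting a Siegel form to one variable in order to exclude negative weights is classical over $\mathbb C$ \cite{Fr}. The use of a power of an elliptic curve, for the sake of its many self-isogenies, is familiar from the work of Chai and Oort \cite{CO}.

\subsection{\bf Notation.} Our conventions for representations are those of \cite{Jan}. Let $G=GL_n$ over $k$, and let $F$ be the Frobenius map, which raises matrix entries to the $p$th power. Weights of the diagonal torus are elements of $\mathbb Z^n$, ordered by dominance. A {\em partition} is a dominant weight $\nu$ with $\nu_n\geq 0$. Put $\la^*=(-\la_n,\dots,-\la_1)$ and $|\la|=\la_1+\dots+\la_n$.

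For $\la$ dominant, $H^0(\la)\subset k[G]$ is the induced module of highest weight $\la$. Multiplication in $k[G]$ gives $G$-maps $H^0(\la)\otimes H^0(\mu)\to H^0(\la+\mu)$, and a product of non-zero elements is non-zero. The twist of a $G$-module $M$ by $F$ is written $M^{(1)}$. Composition with $F$ gives an injective $G$-map
\begin{equation}\label{E:frob}
H^0(\la)^{(1)}\hookrightarrow H^0(p\la).
\end{equation}
We write $M_{\geq 0}$ for the sum of the weight spaces $M_\chi$ with $\chi_i\geq 0$ for all $i$. Finally, $\Mat$ is the affine space of $n\times n$ matrices over $k$.

\section{General Strategy and Techniques}

\subsection{} We will introduce a space $\cR_\la$ of forms which are polynomials in the Hasse--Witt matrix. In Section 3 the filtration of the induced module is used to decide when $\cR_{m\la}\neq 0$ for some $m$. In Section 4 we show that an arbitrary non-zero form of weight $\la$ produces a non-zero element of $\cR_{d\la}$, where $d=|\gfp|$. The two results are combined in Section 5. The present section collects the known facts that we need.

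\subsection{\bf Forms and Frames.} Let $\EE$ be the Hodge bundle on $S$. Its fibre at $x=(A,\theta,\eta)$ is the space of invariant differentials on $A$. Here $\theta$ is the polarization and $\eta$ is the level structure. A {\em frame} at $x$ is an ordered basis $\be$ of this space, written as a row.

Let $\EE_\la$ be the bundle attached to the frame bundle of $\EE$ and the module $H^0(\la)$, so that $\EE_{(1,0,\dots,0)}=\EE$. A form $f\in\cM_\la$ has a value $f(x,\be)\in H^0(\la)$ in each frame, and
\begin{equation}\label{E:frame}
f(x,\be g^{-1})=g\,f(x,\be)\qquad (g\in G).
\end{equation}
In \cite{GK1,Ko1} the bundle $\EE_\la$ carries the label $\la^*$. We ignore the similitude character, whose line bundle is torsion.

The variety $S$ is smooth. We use a toroidal compactification \cite[Chapter IV]{FC} and Koecher's principle \cite{Lan}, which applies because $n\geq 2$.

\begin{theorem}\label{T:koecher} There is a proper variety $\overline S$ containing $S$ as a dense open subset, over which the universal abelian scheme extends to a semi-abelian scheme. Extend $\EE$ and $\EE_\la$ to $\overline S$ by means of its invariant differentials. Then every $f\in\cM_\la$ extends to $\overline S$.
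\end{theorem}

\subsection{\bf The Hasse--Witt Matrix.} Pulling back differentials by the Verschiebung gives a map $\EE\to\EE^{(p)}$. Let $h(x,\be)$ be its matrix in the bases $\be$ and $\be^{(p)}$. Then $h(x,\be g^{-1})=F(g)\,h(x,\be)\,g^{-1}$. From now on $G$ acts on $\Mat$ by
$$
g*h=F(g)hg^{-1}.
$$
By Lang's theorem the invertible matrices form a single dense orbit. They are the matrices of the ordinary abelian varieties. Set
$$
\cR_\la=\bigl(H^0(\la)\otimes k[\Mat]\bigr)^G .
$$
This is the space of $G$-equivariant morphisms $\phi:\Mat\to H^0(\la)$. Each such $\phi$ defines a form $f(x,\be)=\phi(h(x,\be))$. If $\phi\neq 0$, then $f$ is non-zero at every ordinary point.

A zip consists of a vector bundle $\mathcal H$, subbundles $\mathcal C$ and $\mathcal D$, and isomorphisms $(\mathcal H/\mathcal C)^{(p)}\cong\mathcal D$ and $\mathcal C^{(p)}\cong\mathcal H/\mathcal D$. The symplectic zips of rank $2n$ form a smooth irreducible stack with an open dense point, the ordinary one \cite{PWZ}. De Rham cohomology maps $S$ to this stack, with $\mathcal C=\EE$. The map $\EE\to\EE^{(p)}$ is then the composite $\mathcal C\to\mathcal H/\mathcal D\cong\mathcal C^{(p)}$, so it is defined on the stack.

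Let $\cZ_\la$ be the space of sections of $\EE_\la$ on the stack. By definition, $\la\in\Czip$ if $\cZ_{m\la}\neq 0$ for some $m\geq 1$. A section on the stack that vanishes at the ordinary point is zero. Hence
\begin{equation}\label{E:sandwich}
\cR_\la\subseteq\cZ_\la\subseteq\cM_\la .
\end{equation}

\subsection{\bf Hecke Orbits.} The following theorem is due to Chai \cite{Ch}.

\begin{theorem}\label{T:chai} Let $(A_0,\theta_0)$ be an ordinary principally polarized abelian variety of dimension $n$ over $k$. Consider the points $(A,\theta,\eta)$ of $S$ for which there is an isogeny $\al:A_0\to A$ of degree prime to $p$ with $\al^*\theta\in\mathbb Z\theta_0$. These points are Zariski dense in $S$.
\end{theorem}

Chai states this without level structure. The version above follows because forgetting the level structure is an open map.

\subsection{\bf Lifting Invariants.} We use Haboush's theorem in the following form \cite[Appendix to Chapter 1]{MFK}.

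\begin{theorem}\label{T:haboush} Let $\mathcal A\to\mathcal B$ be an equivariant surjection of commutative $k$-algebras on which a reductive group acts rationally. Then every invariant of $\mathcal B$ has a positive power which is the image of an invariant of $\mathcal A$.
\end{theorem}

\subsection{\bf Horn's Problem.} For dominant weights $\la,\nu,\kappa$, let $c^{\kappa}_{\la,\nu}$ be the multiplicity of $\kappa$ in the tensor product of $\la$ and $\nu$ for $GL_n(\mathbb C)$. The module $H^0(\la)\otimes H^0(\nu)$ has a good filtration. Therefore \cite[II.4.16, II.4.21]{Jan}
\begin{equation}\label{E:LR}
\dim\bigl(H^0(\la)\otimes H^0(\nu)\otimes H^0(\kappa^*)\bigr)^G=c^{\kappa}_{\la,\nu}.
\end{equation}
Let $\Horn_n$ be the set of triples of spectra, in decreasing order, of Hermitian $n\times n$ matrices $H_1$, $H_2$ and $H_1+H_2$. The next theorem is due to Klyachko and to Knutson and Tao; see \cite[Theorems 1 and 11]{Fu}.

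\begin{theorem}\label{T:horn}\
\begin{itemize}
\item[(a)] A triple $(\la,\nu,\kappa)$ of weakly decreasing real vectors lies in $\Horn_n$ if and only if $|\kappa|=|\la|+|\nu|$ and
$$
\sum_{l\in K}\kappa_l\leq\sum_{i\in I}\la_i+\sum_{j\in J}\nu_j
$$
for all $(I,J,K)$ in Horn's recursively defined finite list of triples of subsets of $\{1,\dots,n\}$.
\item[(b)] A triple of dominant weights lies in $\Horn_n$ if and only if $c^\kappa_{\la,\nu}\neq 0$.
\end{itemize}
\end{theorem}

\section{The Induced Module and its Polynomial Part}

\subsection{\bf Frobenius Reciprocity.} The Lang map $g\mapsto g*1$ identifies $G/\gfp$ with the open subset $G$ of $\Mat$. Thus
$$
k[\Mat]\subset k[\Mat][{\det}^{-1}]\cong\ind_{\gfp}^G k .
$$
The module on the right is the analogue for $GL_n$ of the module $\mathcal G_1(k)$ of \cite{BNP2}. By Frobenius reciprocity, equivariant morphisms $\phi:G\to H^0(\la)$ correspond to vectors $\phi(1)\in H^0(\la)^{\gfp}$. We first determine which of them are polynomial.

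\begin{lemma}\label{L:cov} Evaluation at $1$ is an isomorphism
$$
\cR_\la\cong H^0(\la)^{\gfp}\cap H^0(\la)_{\geq 0}.
$$
\end{lemma}

\begin{proof} Let $\phi:G\to H^0(\la)$ be equivariant, and write $w=\phi(1)$ as a sum of weight vectors $w_\chi$. Put $h_t=\diag(1,\dots,1,t^{p-1})$. For $t\neq 0$ we have $h_t=\diag(1,\dots,1,t)*1$, so
\begin{equation}\label{E:curve}
\phi(h_t)=\sum_\chi t^{\chi_n}w_\chi .
\end{equation}
If $\phi$ extends to $\Mat$, then $\chi_n\geq 0$ whenever $w_\chi\neq 0$. Since permutation matrices fix $w$, it follows that $w\in H^0(\la)_{\geq 0}$.

Conversely, let $w\in H^0(\la)_{\geq 0}$. Take the least $e\geq 0$ for which $\phi'=\det^e\cdot\,\phi$ extends to $\Mat$, and suppose that $e>0$. By (\ref{E:curve}), $\phi'(h_0)=0$. The zero set of $\phi'$ is stable under $G$, so it contains the orbit of $h_0$. The equation $F(g)h_0=h_0g$ shows that the stabilizer of $h_0$ is $GL_{n-1}(\Fp)\times GL_1(k)$. The orbit therefore has dimension $n^2-1$, and is dense in the irreducible hypersurface $\det=0$. Hence $\det$ divides $\phi'$, contrary to the choice of $e$.
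\end{proof}

\subsection{\bf The Filtration.} Let $\nu$ be a partition whose columns have lengths $a_1,\dots,a_s$. Let $\cF_\nu\subset k[\Mat]$ be the span of the products $\Delta_1\cdots\Delta_s$, where $\Delta_j$ is a minor of size $a_j$. This is a $G$-submodule, and $\cF_\nu\cF_\kappa\subseteq\cF_{\nu+\kappa}$. Put
$$
\cL_\nu=H^0(\nu^*)^{(1)}\otimes H^0(\nu).
$$
The next proposition is the polynomial part of the filtration in \cite[Section 2.3]{BNP2}. Before twisting by $F$, it is the Cauchy filtration of \cite{DEP}. We include a proof because we need its compatibility with products.

\begin{proposition}\label{P:filtration}\
\begin{itemize}
\item[(a)] The modules $\cL_\nu$ can be realized in $k[G\times G]$ in such a way that there are surjective $G$-maps $\sigma_\nu:\cF_\nu\to\cL_\nu$ with $\sigma_{\nu+\kappa}(ff')=\sigma_\nu(f)\sigma_\kappa(f')$.
\item[(b)] The module $k[\Mat]$ has an ascending filtration whose factors are the $\cL_\nu$, one for each partition $\nu$.
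\end{itemize}
\end{proposition}

\begin{proof} For $f\in k[\Mat]$, expand $f(xty^{-1})$ in monomials $t^\chi$, where $x,y\in G$ and $t$ is diagonal. Let $\sigma_\nu(f)\in k[G\times G]$ be the coefficient of $t^\nu$. This map is equivariant when $g$ acts on $k[G\times G]$ by left translation by $(F(g),g)$.

Let $f$ be the minor of size $a$ with rows $I$ and columns $J$, and write $[a]=\{1,\dots,a\}$. The Cauchy--Binet formula gives
$$
f(xty^{-1})=t_1\cdots t_a\,\det(x_{I,[a]})\,\det\bigl((y^{-1})_{[a],J}\bigr)+\text{terms of lower weight in }t .
$$
So for $f\in\cF_\nu$ only monomials $t^\chi$ with $\chi\leq\nu$ occur, and the product formula follows. Products of flag minors of shape $\nu$ span an induced module \cite{DEP}. For the minors of $x$ above this module is $H^0(\nu^*)$, and for those of $y^{-1}$ it is $H^0(\nu)$. Hence $\sigma_\nu(\cF_\nu)\cong\cL_\nu$, which proves (a).

For (b), order the partitions of a fixed integer $e$ by a total order $\preceq$ refining dominance. The submodules $\sum_{\kappa\preceq\nu}\cF_\kappa$ filter the space $\cF_{(e,0,\dots,0)}$ of all homogeneous polynomials of degree $e$. The map $\sigma_\nu$ kills $\cF_\kappa$ for $\kappa\prec\nu$, so the factor indexed by $\nu$ maps onto $\cL_\nu$. By Cauchy's identity the dimensions of the $\cL_\nu$ add up to the dimension of the whole space. All of these surjections are therefore isomorphisms.
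\end{proof}

\subsection{\bf A Criterion for Vanishing.} As in \cite[Section 2.4]{BNP2}, we can test vanishing on the factors.

\begin{proposition}\label{P:vanishing} If $\cR_\la\neq 0$, then $c^{\,p\nu}_{\la,\nu}\neq 0$ for some partition $\nu$.
\end{proposition}

\begin{proof} Taking invariants is left exact. By Proposition~\ref{P:filtration}(b), the module $H^0(\la)\otimes\cL_\nu$ has a non-zero invariant for some partition $\nu$. By (\ref{E:frob}) this module embeds in $H^0(\la)\otimes H^0(p\nu^*)\otimes H^0(\nu)$. Now apply (\ref{E:LR}).
\end{proof}

\subsection{\bf A Criterion for Non-vanishing.} An invariant in one factor need not lift to $k[\Mat]$, but one of its powers does.

\begin{proposition}\label{P:nonvanishing} If $c^{\,p\nu}_{\la,\nu}\neq 0$ for some partition $\nu$, then $\cR_{m\la}\neq 0$ for some $m\geq 1$.
\end{proposition}

\begin{proof} By (\ref{E:LR}) there is a non-zero invariant in $H^0(\la)\otimes H^0(p\nu^*)\otimes H^0(\nu)$. It remains invariant after twisting by $F$. Applying (\ref{E:frob}) to the first and third factors gives a non-zero invariant
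$$
s\in H^0(p\la)\otimes H^0(p\nu^*)^{(1)}\otimes H^0(p\nu)=H^0(p\la)\otimes\cL_{p\nu}.
$$
Proposition~\ref{P:filtration}(a) provides a surjection of commutative graded $G$-algebras
$$
\bigoplus_{j\geq 0}H^0(jp\la)\otimes\cF_{jp\nu}\longrightarrow\bigoplus_{j\geq 0}H^0(jp\la)\otimes\cL_{jp\nu}.
$$
Products in the target are computed in the domain $k[G\times G\times G]$, so all powers of $s$ are non-zero. By Theorem~\ref{T:haboush} some power $s^j$ with $j\geq 1$ lifts to an invariant. The component of degree $j$ of this lift is a non-zero element of $\cR_{jp\la}$.
\end{proof}

\section{Restriction to Modular Curves}

Throughout this section $E$ is a fixed ordinary elliptic curve over $k$, and $\theta_0$ is the product polarization on $E^n$. Choose a non-zero invariant differential on $E$. Its pullbacks by the $n$ projections form a basis $\tau=(\tau_1,\dots,\tau_n)$ of the invariant differentials on $E^n$.

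Let $x=(A,\theta,\eta)\in S(k)$. Call an isogeny $\al:E^n\to A$ {\em admissible} if its degree is prime to $p$ and $\al^*\theta=c\theta_0$ for some integer $c$. Such an isogeny is \'etale. So there is a unique frame $\be_\al$ at $x$ with $\al^*\be_\al=\tau$.

\subsection{\bf Deforming One Factor.} An admissible isogeny places $x$ on $n$ modular curves, and each of them restricts the value of a form at $x$.

\begin{proposition}\label{P:curves} Let $f\in\cM_\la$, and let $\al:E^n\to A$ be admissible. Then $f(x,\be_\al)\in H^0(\la)_{\geq 0}$.
\end{proposition}

\begin{proof} The degree of $\al$ is $c^n$, so $c$ is prime to $p$. The kernel of $\al$ is a maximal isotropic subgroup of $E^n[c]$ for the Weil pairing. Put $m=cN$. Let $Y$ be a connected component of the modular curve of full level $m$ over $k$, with universal curve $\mathcal E$. Choose $y\in Y$ with $\mathcal E_y\cong E$.

Fix $i$ with $1\leq i\leq n$, and consider the abelian scheme
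$$
\mathcal B=E^{i-1}\times\mathcal E\times E^{n-i}
$$
over $Y$. The group scheme $\mathcal B[m]$ is constant, and we identify it with its fibre $E^n[m]$ at $y$. The Weil pairing is constant as well, since $Y$ is connected. Let $\mathcal A=\mathcal B/\ker\al$. Because $\ker\al$ is maximal isotropic in $\mathcal B[c]$, the product polarization multiplied by $c$ descends to a principal polarization of $\mathcal A$. The group scheme $\mathcal A[N]$ is a subquotient of $\mathcal B[m]$, so it is constant and $\eta$ extends over $Y$. We obtain a morphism $Y\to S$ sending $y$ to $x$.

Let $\overline Y$ be the smooth compactification of $Y$. The curve $\mathcal E$ extends to a semi-abelian scheme over $\overline Y$, whose Hodge bundle $\omega$ has positive degree. Since $\overline S$ is proper, our morphism extends to $\iota:\overline Y\to\overline S$. This gives a semi-abelian extension of $\mathcal A$.

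The quotient map $\mathcal B\to\mathcal A$ has a companion $\mathcal A\to\mathcal B$ such that both composites are multiplication by $c$. Both maps extend to the semi-abelian schemes over $\overline Y$ \cite[Proposition I.2.7]{FC}. As $c$ is invertible in $k$, they induce isomorphisms on invariant differentials. Thus
$$
\iota^*\EE\cong\mathcal O^{\,i-1}\oplus\omega\oplus\mathcal O^{\,n-i},
\qquad
\iota^*\EE_\la\cong\bigoplus_\chi H^0(\la)_\chi\otimes\omega^{\chi_i}.
$$
The frame $\be_\al$ is adapted to the first decomposition at $y$.

By Theorem~\ref{T:koecher}, $\iota^*f$ is a section over all of $\overline Y$. Its components with $\chi_i<0$ are sections of sums of line bundles of negative degree, so they vanish. Evaluating at $y$, we see that $f(x,\be_\al)$ has no component of weight $\chi$ with $\chi_i<0$. This holds for every $i$.
\end{proof}

\subsection{\bf Changing the Isogeny.} The next lemma brings the finite group $\gfp$ into play.

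\begin{lemma}\label{L:unitary} Let $\al:E^n\to A$ be admissible and let $g\in\gfp$. Then there is an admissible isogeny $\al':E^n\to A$ with $\be_{\al'}=\be_\al g^{-1}$.
\end{lemma}

\begin{proof} By Deuring's theorem, $R=\operatorname{End}(E)$ is an order in an imaginary quadratic field $K$ in which $p$ splits, and the conductor of $R$ is prime to $p$. The action on differentials is a homomorphism $R\to\Fp$. Let $\mathfrak p$ be its kernel.

Let $U$ be the unitary group over $\mathbb Q$ with $U(\mathbb Q)=\{u\in GL_n(K):\bar u^{\,t}u=1\}$. Projection to the $\mathfrak p$-component identifies $U(\mathbb Q_p)$ with $GL_n(\mathbb Q_p)$. The component at the conjugate prime is the inverse transpose of the $\mathfrak p$-component. The Cayley transform identifies a dense open subvariety of $U$ with an open subvariety of the $\mathbb Q$-vector space of skew-Hermitian matrices. Hence $U(\mathbb Q)$ is dense in $U(\mathbb Q_p)$.

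Choose $u_0\in U(\mathbb Q)$ whose $\mathfrak p$-component lies in $GL_n(\mathbb Z_p)$ and reduces to the transpose $g^t$. Then $u_0$ is integral at both primes above $p$. So there is a positive integer $e\equiv 1\pmod p$ such that $u=eu_0$ has entries in $R$.

Regard $u$ as an endomorphism of $E^n$. The Rosati involution of $\theta_0$ is the conjugate transpose, so $u^*\theta_0=e^2\theta_0$. Therefore $\al'=\al\circ u$ is admissible. Since $u\equiv g^t\pmod{\mathfrak p}$, we have $u^*\tau=\tau g$. It follows that $(\al')^*(\be_\al g^{-1})=\tau$.
\end{proof}

\subsection{\bf Norms.} We can now pass from an arbitrary form to a polynomial in the Hasse--Witt matrix.

\begin{theorem}\label{T:norm} Suppose that $\cM_\la\neq 0$, and let $d=|\gfp|$. Then
\begin{itemize}
\item[(a)] $H^0(\la)_{\geq 0}$ contains a non-zero $\gfp$-submodule of $H^0(\la)$;
\item[(b)] $\cR_{d\la}\neq 0$.
\end{itemize}
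\end{theorem}

\begin{proof} Let $0\neq f\in\cM_\la$. Since $S$ is reduced, Theorem~\ref{T:chai} gives a point $x$ and an admissible isogeny $\al$ such that $v=f(x,\be_\al)\neq 0$. Let $g\in\gfp$, and choose $\al'$ as in Lemma~\ref{L:unitary}. By (\ref{E:frame}) and Proposition~\ref{P:curves},
$$
gv=f(x,\be_\al g^{-1})=f(x,\be_{\al'})\in H^0(\la)_{\geq 0}.
$$
The span of the vectors $gv$ is the submodule required in (a).

For (b), form the product
$$
w=\prod_{g\in\gfp}gv\in H^0(d\la).
$$
It is non-zero and fixed by $\gfp$. It lies in $H^0(d\la)_{\geq 0}$, because weights add under multiplication. Now apply Lemma~\ref{L:cov}.
\end{proof}

\section{The Cone of Weights}

\subsection{\bf Summary.} The results of Sections 3 and 4 answer (1.1.2) and (1.1.3).

\begin{theorem}\label{T:main} Let $n\geq 2$, $N\geq 3$ and $p\nmid N$. For a dominant weight $\la$ of $GL_n$ the following are equivalent.
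\begin{itemize}
\item[(a)] $\la\in C_S$.
\item[(b)] $\la\in\Czip$.
\item[(c)] $\cR_{m\la}\neq 0$ for some $m\geq 1$.
\item[(d)] $c^{\,p\nu}_{m\la,\nu}\neq 0$ for some $m\geq 1$ and some partition $\nu$.
\item[(e)] There are positive semidefinite Hermitian matrices $H$ and $H'$ with the same spectrum such that $pH'-H$ has spectrum $\la$.
\item[(f)] There are real numbers $\nu_1\geq\dots\geq\nu_n\geq 0$ with $(p-1)|\nu|=|\la|$ such that
$$
p\sum_{l\in K}\nu_l-\sum_{j\in J}\nu_j\leq\sum_{i\in I}\la_i
$$
for every triple $(I,J,K)$ in Horn's list.
\end{itemize}
In particular, $C_S$ is the set of integral points of a rational polyhedral cone which does not depend on $N$.
\end{theorem}

\begin{proof} By (\ref{E:sandwich}), (c) implies (b) and (b) implies (a). Theorem~\ref{T:norm}(b) shows that (a) implies (c). Conditions (c) and (d) are equivalent by Propositions~\ref{P:vanishing} and \ref{P:nonvanishing}.

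Both (e) and (f) say that $(\la,\nu,p\nu)\in\Horn_n$ for some real $\nu$ with $\nu_n\geq 0$. For (f) this is Theorem~\ref{T:horn}(a). If (d) holds, then $\nu/m$ is such a vector by Theorem~\ref{T:horn}(b). Conversely, the vectors $\nu$ satisfying (f) form a rational polyhedron. If it is not empty, then it contains a rational point. Clearing denominators and applying Theorem~\ref{T:horn}(b) gives (d). Finally, (f) describes a linear projection of a rational polyhedral cone.
\end{proof}

In the rest of this section $\nu$ denotes the common spectrum of $H$ and $H'$ in (e). We use Weyl's inequalities for the sum $pH'=H+(pH'-H)$. They read
\begin{equation}\label{E:weyl}
p\nu_{i+j-1}\leq\nu_i+\la_j
\qquad\text{and}\qquad
p\nu_{i+j-n}\geq\nu_i+\la_j ,
\end{equation}
whenever the indices lie between $1$ and $n$. Taking $H=H'$ shows that every partition lies in $C_S$.

\subsection{\bf Two Families of Weights.} For twists of the symmetric powers of $\EE$ and of its dual, the answer is a single inequality.

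\begin{corollary}\label{C:two} Let $a\geq b$ be integers.
\begin{itemize}
\item[(a)] $(a,b,\dots,b)\in C_S$ if and only if $a+(p+p^2+\dots+p^{n-1})b\geq 0$.
\item[(b)] $(a,\dots,a,b)\in C_S$ if and only if $(1+p+\dots+p^{n-2})a+p^{n-1}b\geq 0$.
\end{itemize}
\end{corollary}

\begin{proof} (a) Suppose that the weight lies in $C_S$. By (\ref{E:weyl}) we have $b\geq p\nu_{i+1}-\nu_i$ for $i<n$. Also $a+(n-1)b=(p-1)|\nu|$. Hence
$$
a+\sum_{i=1}^{n-1}p^ib\ \geq\ (p-1)|\nu|+\sum_{i=1}^{n-1}(p^i-1)(p\nu_{i+1}-\nu_i)=(p^n-1)\nu_n\geq 0 .
$$
For the converse, by convexity it is enough to realize $(p+\dots+p^{n-1},-1,\dots,-1)$. Put $\nu_i=1+p+\dots+p^{n-i-1}$ for $i<n$, and $\nu_n=0$. Take $H'=\diag(\nu_1,\dots,\nu_n)$ and $H=\diag(\nu_n,\nu_1,\dots,\nu_{n-1})$.

(b) Here (\ref{E:weyl}) gives $a\leq p\nu_i-\nu_{i+1}$ for $i<n$, and $(n-1)a+b=(p-1)|\nu|$. Hence
$$
\sum_{i=0}^{n-2}p^ia+p^{n-1}b\ \geq\ p^{n-1}(p-1)|\nu|-\sum_{i=1}^{n-1}(p^{n-1}-p^{n-1-i})(p\nu_i-\nu_{i+1})=(p^n-1)\nu_n\geq 0 .
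$$
For the converse, put $\nu_i=p^{i-1}+\dots+p^{n-2}$ for $i<n$, and $\nu_n=0$. Take $H'=\diag(\nu_1,\dots,\nu_n)$ and $H=\diag(\nu_2,\dots,\nu_n,\nu_1)$. This realizes the extreme case $a=p^{n-1}$, $b=-(1+p+\dots+p^{n-2})$.
\end{proof}

\subsection{\bf Genus Two and Three.} For $n=2$, Corollary~\ref{C:two} gives the inequality $\la_1+p\la_2\geq 0$ of \cite{GK1}. For $n=3$ we recover the cone of \cite{Ko1,GK2}, now for every $p$.

\begin{corollary} Let $n=3$. A dominant weight $\la$ lies in $C_S$ if and only if
$$
p\la_1+\la_2+p^2\la_3\geq 0\qquad\text{and}\qquad\la_1+p^2\la_2+p\la_3\geq 0 .
$$
\end{corollary}

\begin{proof} Let $\la\in C_S$. Since $|\la|=(p-1)|\nu|$, the two expressions equal
$$
(p-1)(p|\nu|+p\la_3-\la_2)\qquad\text{and}\qquad(p-1)(p|\nu|+p\la_2-\la_1).
$$
By (\ref{E:weyl}) we have $\la_3\geq p\nu_3-\nu_1$, $\ p\nu_3-\nu_2\leq\la_2\leq p\nu_2-\nu_3$, and $\la_1\leq p\nu_1-\nu_3$. So both expressions are at least $(p^3-1)\nu_3\geq 0$.

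Conversely, the two inequalities and dominance define the cone spanned by
$$
(1,1,1),\qquad(p^2+p,-1,-1),\qquad(p^2,p^2,-p-1),\qquad(p,0,-1).
$$
The first three lie in $C_S$ by Corollary~\ref{C:two}. For the last, take $H'=\diag(1,0,0)$ and $H=\diag(0,0,1)$.
\end{proof}

\section{Other Reductive Groups}\label{S:other}

\subsection{\bf Zip Cones.} Let $\bG$ be a connected reductive group over $\Fp$ with Frobenius map $F$, and let $\mu$ be a cocharacter of $\bG$ over $k$. Let $L$ be the centralizer of $\mu$, and let $P_\pm$ be the opposite parabolic subgroups defined by $\mu$. Put $P=P_-$ and $Q=F(P_+)$, with unipotent radicals $U_P$ and $U_Q$.

The zip group $D\subset P\times Q$ is the semidirect product of $U_P\times U_Q$ with $L$, where $L$ is embedded by $l\mapsto(l,F(l))$. It acts on $\bG$ by $(x,y)g=xgy^{-1}$, and the stack of $\bG$-zips of type $\mu$ is $[D\backslash\bG]$ \cite{PWZ}. A dominant weight $\la$ of $L$ lies in the {\em zip cone} if
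$$
\bigl(H^0_L(m\la)\otimes k[\bG]\bigr)^D\neq 0
$$
for some $m\geq 1$. Here $H^0_L$ denotes induced modules for $L$, and $D$ acts on them through its quotient $L$.

Let $\nu$ be a dominant weight of $\bG$, and let $\nu^*$ be the highest weight of the dual of $H^0(\nu)$. The fixed points of a unipotent radical in an induced module form an induced module for the Levi factor \cite[II.2.11, II.5.21]{Jan}. So $H^0(\nu)^{U_P}\cong H^0_L(\nu_P)$ for a dominant weight $\nu_P$ of $L$. Let $N_\nu$ be the pullback of $H^0(\nu^*)^{U_Q}$ along $F:L\to F(L)$, and let $\nu_Q$ be its highest weight. Both $\nu_P$ and $\nu_Q$ depend linearly on $\nu$. Composition with $F$ identifies $N_\nu$ with the space of those functions in $H^0_L(\nu_Q)$ which are $p$th powers in $k[L]$.

\subsection{\bf The General Answer.} The two steps of Section 3 carry over.

\begin{theorem}\label{T:general} A dominant weight $\la$ of $L$ lies in the zip cone if and only if
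$$
\bigl(H^0_L(m\la)\otimes H^0_L(\nu_P)\otimes H^0_L(\nu_Q)\bigr)^L\neq 0
$$
for some $m\geq 1$ and some dominant weight $\nu$ of $\bG$.
\end{theorem}

\begin{proof} As a module for $\bG\times\bG$, the algebra $k[\bG]$ has an ascending filtration with factors $\cL_\nu=H^0(\nu)\otimes H^0(\nu^*)$, one for each dominant $\nu$ \cite[II.4.20]{Jan}. Taking invariants first under $U_P\times U_Q$ gives
\begin{equation}\label{E:layer}
\bigl(H^0_L(\la)\otimes\cL_\nu\bigr)^D=\bigl(H^0_L(\la)\otimes H^0_L(\nu_P)\otimes N_\nu\bigr)^L .
\end{equation}
Since $N_\nu\subseteq H^0_L(\nu_Q)$, the condition is necessary, by left exactness of invariants.

Conversely, take a non-zero invariant as in the statement. Its $p$th power in $k[L]^{\otimes 3}$ is a non-zero element of (\ref{E:layer}) for the pair $(\la',\nu')=(pm\la,p\nu)$. Call this element $s$.

For dominant $\kappa$, let $\cF_\kappa$ be the largest submodule of $k[\bG]$ whose weights for the first copy of $\bG$ are at most $\kappa$. It has $\cL_\kappa$ as a quotient. The resulting map $\bigoplus_j\cF_{j\nu'}\to\bigoplus_j\cL_{j\nu'}$ is a surjection of graded algebras, where the target has its usual multiplication and is a domain \cite{Gr}. Put $I_j=\ind_D^{\bG\times\bG}H^0_L(j\la')$. Then
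$$
\bigoplus_{j\geq 0}I_j\otimes\cF_{j\nu'}\longrightarrow\bigoplus_{j\geq 0}I_j\otimes\cL_{j\nu'}
$$
is a surjection of commutative algebras with an action of $\bG\times\bG$. By Frobenius reciprocity, the induced map on invariants is
$$
\bigoplus_{j\geq 0}\bigl(H^0_L(j\la')\otimes\cF_{j\nu'}\bigr)^D\longrightarrow\bigoplus_{j\geq 0}\bigl(H^0_L(j\la')\otimes\cL_{j\nu'}\bigr)^D .
$$
The target is a domain containing $s$. By Theorem~\ref{T:haboush}, some $s^j$ with $j\geq 1$ lifts to the source. Hence $(H^0_L(j\la')\otimes k[\bG])^D\neq 0$.
\end{proof}

As in (\ref{E:LR}), the space of invariants in Theorem~\ref{T:general} has the same dimension as in characteristic zero. The triples of weights having a multiple with a non-zero invariant are the lattice points of a rational polyhedral cone, whose inequalities are known \cite{BS}. Every zip cone is therefore rational polyhedral, and Theorem~\ref{T:general} describes it as a projection of a linear section of the tensor cone of $L$.

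\end{document}
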